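# The six-functor formalism for logarithmic motives without exactness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Park's stable motivic homotopy category of fs log schemes is a six-functor formalism, with base change for all cartesian squares and Poincaré duality for all vertical log smooth morphisms. The six operations were previously available only on the subcategory of exact motives, with exactness hypotheses in both theorems. We compute $f^!$ for every log smooth $f$, and deduce the Lefschetz duality formula predicted by Park. We also prove finiteness and Verdier biduality theorems.

## 1. Introduction

Fix a separated noetherian scheme $B$ of finite dimension. Let $\mathcal C$ be the category of separated fs log schemes of finite type over $B$, with Zariski log structures and fs fiber products. For $S\in\mathcal C$, let $\mathrm{SH}(S)$ be the stable motivic category of [P1], and let $\mathrm{lSm}/S$ be the category of log smooth $S$-schemes in $\mathcal C$.

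For $f\colon Y\to S$ log smooth, $Y^v\subset Y$ is the open locus where $f$ is vertical, and $\partial_SY$ is its complement. We write $\mathrm{Th}_f$ for the Thom object of the log tangent bundle.

### Previous results

In [P2], Park constructed Gysin isomorphisms and studied purity for the compactified node, as steps towards a six-functor formalism. In [P3, P4] he constructed the six operations on the subcategory $\mathrm{SH}^{\mathrm{ex}}\subset \mathrm{SH}$ generated by *exact* log smooth motives. In that subcategory he proved the projection formula and the following [P4, Theorem 1.3.1]:

- base change $g^*f_!\simeq f'_!g'^*$, provided $f$ or $g$ is $\mathbb Q$-integral;
- Poincaré duality for vertical *exact* log smooth morphisms;
- the Lefschetz formula $f^!F\simeq j_\sharp j^*f^*F\otimes\mathrm{Th}_f$, where $j$ is the inclusion of the vertical locus, provided the base has *trivial* log structure.

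He predicted that the last formula holds for exact log smooth morphisms over any base [P4, §1.3].

For torsion étale sheaves, Kato and Nakayama proved unrestricted proper base change in the full log étale topology [Nak2, Theorem 6.1]. The duality theorems for Kummer étale sheaves in [P5] carry the same restrictions as those above.

### New results

**Theorem A.** *For every proper morphism $f$ in $\mathcal C$, the functor $f_*$ on $\mathrm{SH}$ commutes with arbitrary base change and satisfies the projection formula. The functor $\mathrm{SH}$ extends to a lax symmetric monoidal functor*
$$\mathrm{Corr}(\mathcal C)\to \mathrm{Pr}^{\mathrm L},$$
*with $f_!\simeq f_*$ for proper $f$ and $j_!\simeq j_\sharp$ for open immersions $j$.*

**Theorem B.** *Let $f\colon X\to S$ be any log smooth morphism in $\mathcal C$.*

1. *If $f$ is vertical, then $f_\sharp\simeq f_!(\mathrm{Th}_f\otimes-)$ and $f^!\simeq \mathrm{Th}_f\otimes f^*$.*
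2. *Let $\mathcal V\subset\mathrm{SH}(X)$ be the localizing subcategory generated by the $M_X(Y)(n)$, where $Y\in\mathrm{lSm}/X$ is vertical over $S$. Let $\Gamma$ be the coreflection onto $\mathcal V$. Then*
$$f^!F\simeq \Gamma\mathbf 1\otimes \mathrm{Th}_f\otimes f^*F.$$
3. *If $f$ is exact, then in $\mathrm{SH}^{\mathrm{ex}}$ one has $f^!F\simeq j_\sharp j^*f^*F\otimes \mathrm{Th}_f$, where $j\colon X^v\to X$.*
4. *If $f$ is proper, then $f_*$ and $f_\sharp$ preserve dualizable objects. In particular, $M_S(X)$ is dualizable.*

Part (3) is Park's prediction. Part (4) is a motivic counterpart of the local constancy theorem of Kajiwara–Nakayama [KN].

Let $\pi_Y\colon Y\to\underline Y$ forget the log structure. For $F\in\mathrm{SH}(S)$ and $Y\in\mathrm{lSm}/S$, put
$$\rho_YF=\pi_{Y*}(F|_Y)\in\mathrm{SH}(\underline Y).$$

**Theorem C.**

1. *For every $f$ in $\mathcal C$, the functor $f_!$ preserves compact objects.*
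2. *Let $B$ be the spectrum of a perfect field, and invert its exponential characteristic in $\mathrm{SH}$. Call $F$ finite if every $\rho_YF$ is compact. For $a\colon X\to B$, put $D_X=\underline{\mathrm{Hom}}(-,a^!\mathbf 1)$. Compact objects are finite. Finite objects are stable under $f^*,f_*,f_!,f^!,D_X$, and under $A\otimes-$ and $\underline{\mathrm{Hom}}(A,-)$ for compact $A$. For finite $F$, the map $F\to D_XD_XF$ is invertible.*

The main idea is as follows. The category $\mathrm{SH}$ is defined by imposing invariance under $Y^v\subset Y$. This is a condition on an open direct image, so it is not visibly compatible with base change. On toric models, each boundary divisor is the attractor of a $\mathbb G_m$-action. The condition then becomes the vanishing of a direct image *with compact support*, which does commute with base change.

Theorem A does not follow from the axioms of [P2] alone. The theory $X\mapsto\mathrm{SH}(X-\partial X)$ satisfies those axioms, but violates proper base change for $\mathbb A_{\mathbb N}\to\mathbb A^1$ at the origin.

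### Results used

We use the six operations for schemes [Ayo, CD] and the following facts.

**(I1)** [P1, §2; P2, §2]. An object of $\mathrm{SH}(S)$ is an $\Omega$-spectrum, with respect to $\mathbb G_m$, of presheaves of spectra on $\mathrm{lSm}/S$. Its terms are $\mathbb A^1$-invariant strict Nisnevich sheaves that invert dividing covers and the inclusions $Y^v\subset Y$. For trivial log structure this is the usual $\mathrm{SH}$.

For log smooth $g$, the functor $g^*$ has a left adjoint $g_\sharp$ satisfying base change and the projection formula. The functor $\mathrm{SH}$ is a strict Nisnevich sheaf and sends dividing covers to equivalences. The objects $M_S(Y)(n)$ with $Y$ vertical are compact generators, so every $f_*$ preserves colimits.

**(I2)** [P1, §3]. For a strict closed immersion $i$ with open complement $j$, the functor $i_*$ is fully faithful and $j_\sharp j^*\to\mathrm{id}\to i_*i^*$ is a cofiber sequence.

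**(I3)** [P1, §2.3]. Vertical loci commute with base change. Vertical morphisms are stable under composition and include dividing covers. Given $Y\to X\to S$, verticality of $Y\to S$ implies that of $Y\to X$. If $Y\to X$ is exact, it maps the vertical locus of $Y$ over $S$ into that of $X$.

For $g\colon Y\to S$ log smooth and $f\colon X\to S$, denote base changes by subscripts. There is an exchange map
$$e(g,f)\colon g_\sharp f_{Y*}\to f_*g_{X\sharp},$$
the mate of $f_{Y*}g_X^*\simeq g^*f_*$. Like all mates, it is compatible with composition in each variable and with base change. Let $\Delta$ be the diagonal of $g$. The *purity map* is
$$\mathfrak p_g=e(g,g)\Delta_*\colon g_\sharp\to g_*g_{Y\sharp}\Delta_* .$$
A proper log smooth $g$ is *pure* if $\mathfrak p_g$ is invertible.

**(I4)** [P2, Theorem 3.4.1, §4.1, Proposition 4.2.9]. One has $g_{Y\sharp}\Delta_*\simeq\mathrm{Th}_g\otimes-$. For any $u\colon Y'\to Y$ with graph $\gamma\colon Y'\to Y\times_SY'$, the map $e(g_Y,u)\gamma_*$ is invertible.

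**(I5)** [P2, §1.4, Lemmas 5.1.5 and 5.1.6]. Strict smooth proper morphisms are pure. For any proper log smooth $g$, the map $\mathfrak p_g$ is invertible on $s_*F$ for every section $s$. If it is invertible on all $g^*F$ and $\mathrm{Th}_g^{-1}\otimes g^*F$, then $g$ is pure.

The $\rho_Y$ with $Y$ vertical are jointly conservative. From the definitions,
$$\rho_Yf_*G\simeq \underline{f_Y}_*\,\rho_{X\times_SY}G,\qquad \underline a^*\rho_YF\simeq\rho_{Y'}F\quad\text{for } a\colon Y'\to Y\text{ strict smooth}.\tag{1.1}$$

## 2. Toric models and contraction

Monoids are written additively. Charts are fs monoids with free group completion; these exist Zariski locally.

Let $P$ be a chart of $S$. A *toric $S$-scheme* is
$$S_Q=S\times_{\mathbb A_P}\mathbb A_Q,$$
where $Q\supset P$ is fs and $Q^{\mathrm{gp}}/P^{\mathrm{gp}}$ is free. It is log smooth over $S$, and the split torus $T$ with character group $Q^{\mathrm{gp}}/P^{\mathrm{gp}}$ acts on it over $S$.

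**Lemma 2.1.** *Let $f\colon X\to S$ be a morphism and $P$ a chart of $S$. Zariski locally on $X$ there is a strict $S$-morphism $X\to S_Q$. If $f$ is vertical, one can take $P\to Q$ vertical. If $f$ is log smooth, the action map $T\times X\to S_Q$ is strict smooth.*

*Proof.* At $x\in X$, split $\mathcal M^{\mathrm{gp}}_{X,x}\to\overline{\mathcal M}{}^{\mathrm{gp}}_{X,x}$. Let $Q$ be the inverse image of $\mathcal M_{X,x}$ in $P^{\mathrm{gp}}\oplus\overline{\mathcal M}{}^{\mathrm{gp}}_{X,x}$. It is a chart near $x$ by [Kat, Lemma 2.10]. Since $Q\supset P$ and $Q/Q^\times=\overline{\mathcal M}_{X,x}$, the first two claims follow.

The action map is strict, because the action changes the chart by units. On log differentials it induces
$$\mathcal O\otimes Q^{\mathrm{gp}}/P^{\mathrm{gp}}\to\Omega^1_T\oplus\Omega^1_{X/S},$$
whose first component is invertible. If $f$ is log smooth, the action map is therefore log smooth [Kat, Proposition 3.12]. ∎

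Embedding an affine open of $X$ in an affine space over $S_Q$ gives:

**(2.1)** Zariski locally on the source, every morphism of $\mathcal C$ is a strict closed immersion followed by a log smooth morphism.

Let $H$ be a facet of $Q$ containing $P$. It is the zero set of a primitive homomorphism $\lambda\colon Q\to\mathbb N$. This grades $\mathcal O_S\otimes_{\mathbb Z[P]}\mathbb Z[Q]$ in nonnegative degrees, with degree zero part $\mathcal O_S\otimes_{\mathbb Z[P]}\mathbb Z[H]$. The corresponding $\mathbb G_m$-action comes from a cocharacter of $T$. We obtain a projection, and a zero section of underlying schemes,
$$r_H\colon S_Q\to S_H,\qquad i_H\colon\underline{S_H}\to\underline{S_Q}.$$

A point of $S_Q$ is non-vertical exactly when $P$ and the elements of $Q$ invertible at that point lie in a common proper face. Every proper face lies in a facet. Hence
$$\partial_SS_Q=\bigcup_{H\supset P}\operatorname{im}(i_H).\tag{2.2}$$

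The next lemma concerns ordinary schemes. It is the contraction principle of Springer and Braden; see [Ric]. We include the standard argument in the form we need.

**Lemma 2.2.** *Let $V=\operatorname{Spec}_Z\bigoplus_{n\ge0}A_n$ be of finite type, with $A_0=\mathcal O_Z$, projection $r$ and zero section $i$. Suppose that the pullbacks of $G\in\mathrm{SH}(V)$ along the action and the projection $\mathbb G_m\times V\to V$ are isomorphic. Then $i^!G\simeq r_!G$ and $r_*G\simeq i^*G$.*

*Proof.* Let $u$ be the complement of $i$ and put $E=u_*u^*G$. Then $i^!E=0$, and $E$ satisfies the hypothesis by smooth base change. For the first claim we must show that $r_!E=0$.

Let $m,q\colon\mathbb A^1\times V\to V$ be the action and the projection. Put $\tau(t,v)=(t,tv)$ and $R=\mathrm{id}\times r$, so that $m=q\tau$ and $R\tau=R$. Write $z$ for the inclusions at $t=0$.

Since $mz=ir$, we have $z^!m^!E=0$. Thus $m^!E$ is the $*$-extension of its restriction to $t\ne0$. The hypothesis therefore gives a map $\phi\colon q^!E\to m^!E$ that is invertible over $t\neq0$. Consider
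$$\epsilon\colon R_!q^!E\xrightarrow{R_!\phi}R_!m^!E=R_!\tau_!\tau^!q^!E\to R_!q^!E.$$

We have $R_!q^!E\simeq p^!r_!E$, where $p\colon\mathbb A^1_Z\to Z$, and $p^!$ is fully faithful. So $\epsilon=p^!\epsilon_0$ for an endomorphism $\epsilon_0$ of $r_!E$. As $\epsilon$ is invertible over $t\neq0$, the map $\epsilon_0$ is invertible.

On the other hand, the natural map $r_!z^!\to z^!R_!$ is invertible on $q^!E$. By naturality, $z^!R_!\phi$ factors through $r_!z^!m^!E=0$. Hence $\epsilon_0=z^!\epsilon=0$, and $r_!E=0$.

For the second claim take $E=u_!u^*G$, reverse the arrows, and interchange $*$ and $!$. ∎

## 3. Proper base change

**Theorem 3.1.** *Let $j\colon U\to S$ be an open immersion and $F\in\mathrm{SH}(U)$. For every $Y\in\mathrm{lSm}/S$, the object $\rho_Yj_\sharp F$ is the extension by zero of $\rho_{Y_U}F$.*

*Proof.* Let $\mathrm{SH}'(S)\supset\mathrm{SH}(S)$ be defined as in (I1), but without dividing invariance and vertical invariance. It is a reflective subcategory of $\mathbb G_m$-prespectra of presheaves; call the reflection $L$. Extend $\rho_Y$ to prespectra as restriction along
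$$\mathrm{Sm}/\underline Y\to\mathrm{lSm}/S,\qquad V\mapsto V\times_{\underline Y}Y.$$
The second formula in (1.1) still holds on $\mathrm{SH}'(S)$.

*Step 1: $\rho_Y$ carries $L$ to the ordinary stable motivic localization.* The displayed functor is continuous and cocontinuous for the Nisnevich topologies. It also commutes with products with $\mathbb A^1$ and $\mathbb G_m$. Hence $\rho_Y$ commutes with sheafification, the singular construction, $\Omega_{\mathbb G_m}$, and colimits of presheaves. On both sites, stable localization consists of levelwise motivic localization followed by $E_n\mapsto\operatorname{colim}_k\Omega^k_{\mathbb G_m}E_{n+k}$. Both steps are built from the listed operations.

*Step 2: extension by zero in $\mathrm{SH}'$.* On prespectra, restriction to $U$ has a left adjoint $j_0$. Its value $(j_0F)(V)$ is $F(V)$ if $V\to S$ factors through $U$, and zero otherwise. This formula commutes with $\rho_Y$. Put $G=Lj_0F$. By Step 1,
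$$\rho_YG\text{ is the extension by zero of }\rho_{Y_U}F.\tag{3.1}$$
It remains to prove that $G\in\mathrm{SH}(S)$, for then $G=j_\sharp F$ by adjunction.

*Step 3: dividing invariance.* We need $\rho_YG\to\underline w_*\rho_{Y'}G$ to be invertible for each dividing cover $w\colon Y'\to Y$. This holds over $U$. Over the complement both sides vanish, by (3.1) and proper base change for schemes.

*Step 4: vertical invariance.* Vertical invariance says that each $\rho_YG$ is the $*$-extension of its restriction to $Y^v$. Equivalently, its $!$-restriction to $\partial_SY$ vanishes.

This condition is Zariski local on $Y$ and is preserved by strict smooth pullback. It can be checked after pullback along $T\times Y\to Y$. By Lemma 2.1, we may shrink $S$ and assume $Y=S_Q$.

By (2.2) and localization, it suffices to prove $i_H^!\rho_YG=0$ for every facet $H\supset P$. The action and the projection $\mathbb G_m\times Y\to Y$ are strict smooth $S$-morphisms. So $\rho_YG$ satisfies the hypothesis of Lemma 2.2 by (1.1), and
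$$i_H^!\rho_YG\simeq\underline{r_H}_!\,\rho_YG.$$
Over $U$ the left side vanishes, because $F\in\mathrm{SH}(U)$. Over the complement of $U$ the right side vanishes, by (3.1) and base change for $\underline{r_H}_!$. The object is therefore zero. ∎

**Theorem 3.2.** *For proper $f\colon X\to S$, the functor $f_*$ commutes with every base change in $\mathcal C$.*

*Proof.* Log smooth base change holds by (I1). By (2.1), it suffices to treat a strict closed immersion $i\colon Z\to S$. Let $j$ be its complement.

Applying Theorem 3.1 to $j_\sharp j^*E\to E$ shows that $i^*E=0$ if and only if every $\rho_YE$ vanishes over $Z$. Now
$$\rho_Yf_*j_{X\sharp}G\simeq\underline{f_Y}_*\,\rho_{X\times_SY}j_{X\sharp}G$$
vanishes over $Z$, by Theorem 3.1 and proper base change for schemes. Thus $i^*f_*j_{X\sharp}=0$.

The map $i^*f_*\to f_{Z*}i_X^*$ is therefore invertible on the image of $j_{X\sharp}$. It is invertible on the image of $i_{X*}$ by full faithfulness. Conclude by (I2). ∎

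## 4. The exchange theorem

Call a log smooth morphism $g$ *good* if $e(g',f)$ is invertible for every base change $g'$ of $g$ and every proper $f$ with the same target as $g'$. Call a family of morphisms to $S$ *detecting* if its pullback functors are jointly conservative after every base change.

**Theorem 4.1.** *Every vertical log smooth morphism is good.*

We first record the formal properties of goodness.

**Lemma 4.2.**

1. *Good morphisms are stable under composition and base change. Open immersions and dividing covers are good.*
2. *If $\{u_i\colon Y_i\to Y\}$ is detecting and all $u_i$ and $gu_i$ are good, then $g$ is good.*
3. *If $\{S_i\to S\}$ is detecting and all $g_{S_i}$ are good, then $g$ is good.*
4. *A proper log smooth morphism whose base changes are all pure is good.*
5. *Strict smooth morphisms are good.*

*Proof.* (1) Composition follows by pasting mates. For an open immersion, the exchange map is invertible on the open set, and both sides vanish on the complement by Theorem 3.2. Dividing covers induce equivalences.

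(2) By pasting, $e(g,f)$ is invertible on the images of the $(u_i)_{X\sharp}$. These images generate under colimits, and all the functors involved preserve colimits.

(3) By Theorem 3.2 and (I1), the pullback of $e(g,f)$ to $S_i$ is the exchange map over $S_i$.

(4) Put $Y'=X\times_SY$ and $h=fg_X=gf_Y$. The graph $\gamma\colon Y'\to Y\times_SY'$ of $f_Y$ is also the diagonal of $g_X$. The two factorizations of $h$ give two expressions for $e(g,h)\gamma_*$:
$$f_*\mathfrak p_{g_X}\circ e(g,f)\simeq g_*\bigl(e(g_Y,f_Y)\gamma_*\bigr)\circ\mathfrak p_gf_{Y*}.$$
By purity and (I4), all factors other than $e(g,f)$ are invertible.

(5) By (4) and (I5), projective spaces and strict finite étale maps are good. A strict étale map is finite over the strata of a stratification of its target, so it is good by (3) and (I2). A strict smooth map is locally étale over an affine space. Apply (1) and (2). ∎

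### The node

For $t\in\Gamma(S,\mathcal M_S)$, let $N_t=S\times_{\mathbb A_{\mathbb N}}\mathbb A_{\mathbb N^2}$ be the node. In multiplicative notation its equation is $xy=t$.

The following purity statement is [P2, Theorem 5.2.11]. We rework its proof, for the reason given in Remark 6.3.

**Lemma 4.3.** *The node $N_t\to S$ is open in a proper log smooth $W\to S$ whose base changes are all pure. Hence it is good.*

*Proof.* Glue to $N_t$ two copies $U_0,U_\infty$ of $S\times\mathbb A^1$, with coordinates $y^{-1}$ and $x^{-1}$. This gives the proper log smooth morphism $g\colon W\to S$ of [P2], whose formation commutes with base change. The origins of $U_0,U_\infty$ are disjoint strict sections $s_0,s_\infty$.

Fix $n\in\mathbb Z$ and $F\in\mathrm{SH}(S)$. For log smooth $h\colon Z\to S$, put $G_Z=\mathrm{Th}_h^{\otimes n}\otimes h^*F$. The objects $h_\sharp G_Z$ and $h_*G_Z$ are functorial for log étale maps, and both functors invert dividing covers. They also invert $Z^v\subset Z$. Indeed, Mayer–Vietoris reduces this to the case of trivial tangent bundle. There the two objects are twists of $M_S(Z)\otimes F$ and $\underline{\mathrm{Hom}}(M_S(Z),F)$.

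Let $W^+$ be obtained from $W$ by replacing $U_\infty$ with $S\times\mathbb A_{\mathbb N}$. Its vertical locus is $W-s_\infty$. It is also the log blow-up of $S\times(\mathbb P^1,\infty)$ along the ideal $(y,t)$, where $y$ is the coordinate at infinity. The vertical locus of $S\times(\mathbb P^1,\infty)$ is $U_0$. Hence both functors invert
$$U_0\subset W-s_\infty,\quad\text{and by symmetry}\quad U_\infty\subset W-s_0.\tag{4.1}$$

Let $j,j'$ be the complements of $s_\infty,s_0$, and put $G=G_W$. By the octahedral axiom,
$$E:=\operatorname{cofib}(s_{0*}s_0^!G\to j_\sharp j^*G)\simeq\operatorname{fib}(j'_*j'^*G\to s_{\infty*}s_\infty^*G).$$
Let $p\colon\mathbb A^1_S\to S$ be the projection and $s$ its zero section.

By (4.1), $g_\sharp E$ is the cofiber of $p_\sharp s_*s^!p^*F'\to p_\sharp p^*F'\simeq F'$, for a twist $F'$ of $F$. This map is the counit for the equivalence $p_\sharp s_*$. So $g_\sharp E=0$.

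By (4.1) with $n+1$ in place of $n$, the object $g_*(\mathrm{Th}_g\otimes E)$ is the fiber of $p_*p^*F''\to s^*p^*F''$, for a twist $F''$ of $F$. It vanishes by $\mathbb A^1$-invariance.

Thus $\mathfrak p_g$ is invertible on $E$. By (I5) it is invertible on objects supported on the two sections, hence on $G$. Taking $n=0,-1$ and using (I5) again proves purity. ∎

### Reduction to the node

We extract roots by log smooth base changes, an idea taken from [P2, §3.3].

**Lemma 4.4.** *Given $t\in\Gamma(S,\mathcal M_S)$ and $n\ge1$, there is a detecting morphism $R\to S$ on which $t=nx+u$, with $x\in\Gamma(R,\mathcal M_R)$ and $u$ a unit.*

*Proof.* We may take $S=B\times\mathbb A_{\mathbb N}$. In $\mathbb Z^2$, projected to the first coordinate, take the fan with maximal cones $\langle(n,1),(0,1)\rangle$ and $\langle(n,1),(0,-1)\rangle$. It defines a log smooth $S$-scheme $Y=Y_+\cup Y_-$. Put $R=Y_+\cap Y_-$. The characters $x=(0,1)$ and $u=(1,-n)$ give the required equation on $R$.

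Since $R=Y_+^v=Y_-^v$, Mayer–Vietoris gives $M_S(R)\simeq M_S(Y)$. Inserting the ray $(1,0)$ gives a dividing cover of $Y$ with a section over $S$. So $M_S(R)\to\mathbf 1$ has a section. After any base change $c$ of $R\to S$, every object $F$ is therefore a retract of $c_\sharp c^*F$. ∎

**Lemma 4.5.** *Let $S_Q$ be toric, with $Q^{\mathrm{gp}}=P^{\mathrm{gp}}\oplus\mathbb Z$ and $Q\cap P^{\mathrm{gp}}=P$. If the last coordinate takes both signs on $Q$, then $S_Q$ becomes a node over the members of a detecting family. Otherwise it becomes the product with $\mathbb A_{\mathbb N}$.*

*Proof.* For sections of $\mathcal M^{\mathrm{gp}}$, write $a\le b$ if $b-a\in\mathcal M$. Choose generators of $Q$, and scale those outside $P$ so that their last coordinates are $\pm n$ for a common $n$. By saturation, $S_Q$ represents the functor
$$Z\mapsto\{m\in\Gamma(Z,\mathcal M_Z^{\mathrm{gp}}):\ a_i\le nm\ (i\in I),\quad nm\le b_j\ (j\in J)\}.$$
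Here $a_i,b_j\in P^{\mathrm{gp}}$ and $b_j-a_i\in Q\cap P^{\mathrm{gp}}=P$.

Subdivide the dual cone of $P$ by the hyperplanes $a_i=a_{i'}$ and $b_j=b_{j'}$. On each resulting affine chart, both lists are totally ordered. By Lemma 4.4 we may also make all $a_i,b_j$ divisible by $n$ up to units.

If $I$ and $J$ are nonempty, the conditions now read $a\le m\le b$, with $a\le b$. This is $N_{b-a}$. Otherwise they read $a\le m$ or $m\le b$, which gives $\mathbb A_{\mathbb N}$. ∎

*Proof of Theorem 4.1.* By Lemmas 2.1 and 4.2, it suffices to treat $S_Q\to S$ with $P\to Q$ vertical. Here we use that $T\times Y\to Y$ is strict smooth and has a section, so it is good and detecting.

Write $Q^{\mathrm{gp}}=P^{\mathrm{gp}}\oplus\mathbb Z^d$ and put $Q_k=Q\cap(P^{\mathrm{gp}}\oplus\mathbb Z^k)$. By verticality, every element of $Q^{\mathrm{gp}}$ lies in $Q$ after adding an element of $P$. Hence $Q_k^{\mathrm{gp}}=P^{\mathrm{gp}}\oplus\mathbb Z^k$, and for $k\ge1$ the last coordinate takes both signs on $Q_k$.

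Each $S_{Q_k}\to S_{Q_{k-1}}$ is good by Lemmas 4.5, 4.3 and 4.2(3). Since $Q_0^{\mathrm{gp}}=P^{\mathrm{gp}}$, the scheme $S_{Q_0}$ is open in a dividing cover of $S$, so $S_{Q_0}\to S$ is good too. ∎

**Corollary 4.6.** *For proper $f\colon X\to S$, the map $F\otimes f_*G\to f_*(f^*F\otimes G)$ is invertible.*

*Proof.* Both sides commute with colimits and twists in $F$. We may take $F=g_\sharp\mathbf 1$ with $g$ vertical log smooth. The map is then $e(g,f)$ evaluated on $g_X^*G$. ∎

*Proof of Theorem B(4).* For dualizable $E\in\mathrm{SH}(X)$, the canonical maps give
$$\underline{\mathrm{Hom}}(f_\sharp E^\vee,F)\simeq f_*(E\otimes f^*F)\simeq f_*E\otimes F.$$
So $f_\sharp E^\vee$ is dualizable, with dual $f_*E$. ∎

## 5. Construction of the formalism

A compactification of $\underline X$ does not come with a log structure. We therefore compactify locally and up to subdivision, and then glue. We use three general results.

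**(G1)** Let $\mathcal D$ be an ordinary category with finite limits, with a functor $\mathcal D^{\mathrm{op}}\to\mathrm{CAlg}(\mathrm{Pr}^{\mathrm L})$. Let $\mathcal I,\mathcal P$ be classes containing the isomorphisms and stable under composition, base change and diagonals. Suppose every morphism is $pj$ with $j\in\mathcal I$ and $p\in\mathcal P$. Suppose the adjoints $j_\sharp$ and $p_*$ exist, satisfy base change and the projection formula, and have invertible exchange maps. Then the functor extends to a six-functor formalism in which $\mathcal I$ is cohomologically étale and $\mathcal P$ is cohomologically proper. This is the Liu–Zheng construction [HM, Proposition 3.3.3; DK].

**(G2)** A formalism on a full subcategory extends, by right Kan extension, to the morphisms representable in that subcategory [Man, Proposition A.5.16].

**(G3)** A presentable formalism extends to a larger class of morphisms if these lie in the original class locally on the source for universal $!$-covers [Man, Proposition A.5.14; HM, §3.4].

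We also use that cohomological properness and étaleness are stable under composition and local on the target [HM, §4.6]. They identify $f_!$ with $f_*$ and $f_\sharp$ respectively, compatibly with base change.

A *subdivision* in $\mathcal C$ is a finite composite of base changes of toric morphisms $\mathbb T_{\Sigma'}\to\mathbb T_\Sigma$, where $\Sigma'$ subdivides $\Sigma$. Subdivisions are monomorphisms, stable under composition and base change. They therefore admit a calculus of right fractions.

The localization $\mathcal D$ of $\mathcal C$ at subdivisions is thus an ordinary category, and is also the $\infty$-categorical localization. The functor $\mathcal C\to\mathcal D$ preserves finite limits. Every object of $\mathcal D_{/S}$ is isomorphic to one coming from $\mathcal C_{/S}$. By (I1), $\mathrm{SH}$ descends to $\mathcal D$.

Call $X$ *framed* if it has a map to some $\mathbb A_{\mathbb N^n}$ such that $\mathbb Z^n\to\overline{\mathcal M}{}^{\mathrm{gp}}_{X,x}$ is surjective for all $x$. Log schemes with a chart are framed. Subdivisions of framed objects are framed, and so are fiber products of two framed objects over any base. The framed objects thus span a full subcategory $\mathcal D_0\subset\mathcal D$ closed under finite limits.

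**Lemma 5.1.** *If $X\to S$ is a morphism of framed objects, there is a subdivision $X'\to X$ such that $X'\to S$ is an open immersion followed by a proper morphism.*

*Proof.* First let $Z\to\mathbb A_{\mathbb N^n}$ be any frame. By [Kat, Lemma 2.10], finitely many opens covering $Z$ have charts $P_i$ with $\mathbb N^n\subset P_i\subset\mathbb Z^n$. Subdivide the orthant by finitely many rational hyperplanes, so that each dual cone $P_i^\vee$ is a union of cones of the resulting fan $\Sigma$. Then $Z\times_{\mathbb A_{\mathbb N^n}}\mathbb T_\Sigma\to\mathbb T_\Sigma$ is strict.

Now choose frames of $X$ and $S$, of sizes $a$ and $b$. Both $X$ and $S\times\mathbb A_{\mathbb N^a}$ are framed over $\mathbb A_{\mathbb N^{b+a}}$. Choose one set of hyperplanes that works for both. The induced map of subdivisions $X'\to Y$ is then strict.

These hyperplanes and the coordinate hyperplanes define a fan $\overline\Sigma$ with support $\mathbb R_{\ge0}^b\times\mathbb R^a$. The scheme $Y$ is open in $\overline Y=S\times_{\mathbb A_{\mathbb N^b}}\mathbb T_{\overline\Sigma}$, which is proper over $S$. Apply Nagata's theorem to the strict morphism $X'\to\overline Y$. ∎

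*Proof of Theorem A.* The first assertion is Theorem 3.2 together with Corollary 4.6.

In $\mathcal D_0$, define two classes:

- $\mathcal I$ consists of the monomorphisms all of whose base changes have a left adjoint to pullback satisfying base change and the projection formula;
- $\mathcal P$ consists of the morphisms $p$ such that, for all base changes of $p$ and of its diagonal, direct image satisfies base change and the projection formula.

Both classes are stable under composition, base change and diagonals. They contain the open immersions and the proper morphisms, respectively. Lemma 5.1 gives the factorizations.

For $j\in\mathcal I$, base change shows that $j_\sharp$ is fully faithful. So pullback along any base change $j'$ of $j$ is essentially surjective. On an object $j'^*G$, the exchange map is the projection isomorphism
$$j_\sharp\mathbf 1\otimes p_*G\simeq p_*(p^*j_\sharp\mathbf 1\otimes G).$$
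Thus (G1) gives a formalism on $\mathcal D_0$.

Every object of $\mathcal C$ has a finite open cover by framed objects, and these opens remain framed after pullback to framed objects. By Zariski descent, the right Kan extension of $\mathrm{SH}|_{\mathcal D_0}$ is therefore $\mathrm{SH}$. So (G2) extends the formalism to the morphisms of $\mathcal D$ representable in $\mathcal D_0$. These include strict morphisms, diagonals, and all morphisms with framed source.

Open immersions are cohomologically étale, since this is local on the target. Finite open covers are consequently universal $!$-covers. Now (G3) extends the formalism to all morphisms of $\mathcal D$. Pull it back to $\mathcal C$.

Finally, a proper $f$ factors as $X\to\underline X\times_{\underline S}S\to S$. Zariski locally on its target, each factor is a proper morphism of framed objects. So $f$ is cohomologically proper. ∎

## 6. Duality

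For $g$ log smooth and $f$ arbitrary, the mate of the base change isomorphism is a map
$$e_!(g,f)\colon g_\sharp f_{Y!}\to f_!g_{X\sharp}.$$
It equals $e(g,f)$ for proper $f$ and is invertible for open immersions $f$. As in [Nak1, 5.4], compactifying $\underline X\to\underline S$ gives a factorization
$$f=pjq,\qquad p,q\text{ proper},\quad j\text{ an open immersion}.\tag{6.1}$$
By Theorem 4.1, **$e_!(g,f)$ is invertible for every $f$ when $g$ is vertical.**

Now let $f\colon X\to S$ be log smooth. By (I4) we have a map
$$\mathfrak p_f=e_!(f,f)\Delta_*\colon f_\sharp\to f_!(\mathrm{Th}_f\otimes-).$$
It is invertible if $f$ is vertical. Passing to right adjoints completes the proof of Theorem B(1).

**Lemma 6.1.** *For log smooth $h\colon Y\to S$ and $F\in\mathrm{SH}(S)$, the $*$-restriction of $K_Y:=\pi_{Y*}h^!F$ to $\partial_SY$ is zero.*

*Proof.* For strict smooth $a\colon Y'\to Y$, Theorem B(1) gives $K_{Y'}\simeq\mathrm{Th}_a\otimes\underline a^*K_Y$. By Lemma 2.1 we may therefore assume $Y=S_Q$. The same formula shows that $K_Y$ satisfies the hypothesis of Lemma 2.2.

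For a facet $H\supset P$, let $h_H\colon S_H\to S$ be the projection. Then
$$i_H^*K_Y\simeq\underline{r_H}_*K_Y\simeq\pi_{S_H*}r_{H*}r_H^!h_H^!F\simeq\pi_{S_H*}\underline{\mathrm{Hom}}(r_{H!}\mathbf 1,h_H^!F).$$
By (2.2), it suffices to show that $r_{H!}\mathbf 1=0$.

Lemma 4.5 and base change reduce this to the projection $r\colon B\times\mathbb A_{\mathbb N}\to B$. For that map, Lemma 2.2 and vertical invariance give
$$r_!\mathbf 1\simeq\underline r_!\,\rho_{B\times\mathbb A_{\mathbb N}}\mathbf 1\simeq i^!\rho_{B\times\mathbb A_{\mathbb N}}\mathbf 1=0,$$
where $i$ is the origin. ∎

**Lemma 6.2.** *Let $j\colon X^v\to X$ be the vertical locus of $f$. If $Y\in\mathrm{lSm}/X$ is exact and vertical over $X$, then $\rho_Y$ inverts $j_\sharp j^*f^!F\to f^!F$.*

*Proof.* By Theorem B(1), $\rho_Yf^!F$ is a Thom twist of $K_Y$. By (I3), the preimage of $\partial_SX$ lies in $\partial_SY$. Apply Lemma 6.1 and Theorem 3.1. ∎

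*Proof of Theorem B(2).*

*Step 1: $f^!F\in\mathcal V$.* By Mayer–Vietoris we may assume that $X$ has a chart. For each subdivision $\Sigma$ of its dual cone, let $X_\Sigma\to X$ be the resulting dividing cover. Let $v_\Sigma\colon X_\Sigma^v\to X$ be the map from its vertical locus over $S$.

The functors $v_{\Sigma\sharp}$ are fully faithful. Their images lie in $\mathcal V$ and increase under refinement. The corresponding coreflections give a map
$$\operatorname{colim}_\Sigma v_{\Sigma\sharp}v_\Sigma^*f^!F\to f^!F.$$

Test this map on a compact generator $M_X(Y)(n)$, with $Y$ vertical over $X$. For all sufficiently fine $\Sigma$, the morphism $Y\times_XX_\Sigma\to X_\Sigma$ is exact [Ogu, Theorem III.2.6.7]. For such $\Sigma$, Lemma 6.2 applied to $X_\Sigma$ shows that the $\Sigma$-term already induces an equivalence on mapping spectra. So the displayed map is invertible.

*Step 2: $\mathfrak p_f$ is invertible on $\mathcal V$.* Let $h\colon Y\to X$ be log smooth with $fh$ vertical. Then $h$ is vertical. Pasting gives
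$$e_!(fh,f)\simeq e_!(f,f)(h\times1)_\sharp\circ f_\sharp e_!(h,p_1),$$
where $p_1\colon X\times_SX\to X$ is the first projection. Hence $e_!(f,f)$ is invertible on the image of $(h\times1)_\sharp$. By Theorem 4.1, $\Delta_*h_\sharp\simeq(h\times1)_\sharp\gamma_*$, where $\gamma$ is the graph of $h$. So $\mathfrak p_fh_\sharp$ is invertible.

By adjunction, $\Gamma$ inverts $\mathrm{Th}_f^{-1}\otimes f^!F\to f^*F$. The subcategory $\mathcal V$ is a tensor ideal, by (I3) and generation by vertical motives. With Step 1, this gives
$$f^!F\simeq\mathrm{Th}_f\otimes\Gamma f^*F.$$

*Step 3: $\Gamma G\simeq\Gamma\mathbf 1\otimes G$.* The right side belongs to $\mathcal V$. For $h$ as in Step 2, the image of $h_\sharp$ lies in $\mathcal V$, so $h^*\Gamma\mathbf 1\simeq\mathbf 1$. Thus every such $h^*$ inverts $\Gamma\mathbf 1\otimes G\to G$, and this map is the coreflection. ∎

*Proof of Theorem B(3).* Let $\varphi\colon\mathrm{SH}^{\mathrm{ex}}\to\mathrm{SH}$ be the inclusion and $\psi$ its right adjoint. Since the generators are compact, $\psi$ preserves colimits. It therefore has a right adjoint $\chi$, and $\psi\chi\simeq\mathrm{id}$.

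A map is inverted by $\psi$ exactly when it is inverted by $\rho_Y$ for all exact vertical $Y$. So $\psi$ commutes with extension by zero, by Theorem 3.1. By adjunction, it also commutes with direct images, Thom twists, and exact log smooth pullbacks.

Park's functor $f_!^{\mathrm{ex}}$ is $p_*j_\sharp q_*$, computed in $\mathrm{SH}^{\mathrm{ex}}$ from a factorization (6.1) [P3, §1]. Hence $f_!^{\mathrm{ex}}\simeq\psi f_!\varphi$, and its right adjoint is $\psi f^!\chi$.

Now let $f$ be exact and let $j\colon X^v\to X$. Lemma 6.2 and Theorem B(1) give
$$\psi f^!\chi F\simeq\psi j_\sharp(fj)^!\chi F\simeq j_\sharp\psi\bigl(\mathrm{Th}_{fj}\otimes(fj)^*\chi F\bigr)\simeq j_\sharp j^*f^*F\otimes\mathrm{Th}_f.\qquad∎$$

**Remark 6.3.** Let $S$ be the standard log point with generator $t$, and let $X=S\times\mathbb A_{\mathbb N}$ with coordinate $m$. The condition "$m-t$ is a unit" defines a log étale monomorphism $V\simeq S\times\mathbb G_m\to X$. The scheme $V$ is vertical over $S$, but $V\times_XX^v=\emptyset$. Thus the formula in B(3) is false in the full category $\mathrm{SH}$, and must be replaced there by B(2).

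The same example shows that $f^*\to j_*j^*f^*$ need not be invertible in $\mathrm{SH}$, contrary to the statement of [P2, Proposition 2.3.6]. That proposition is used in [P2] only for purity of the compactified node, which Lemma 4.3 proves without it.

## 7. Finiteness and biduality

*Proof of Theorem C(1).* By compact generation, it suffices to show that $f^!$ preserves colimits. This is Zariski local on the source. By (2.1), we may assume that $f$ is log smooth or a strict closed immersion. The first case follows from Theorem B(2). The second follows from the fiber sequence $i_*i^!\to\mathrm{id}\to j_*j^*$. ∎

*Proof of Theorem C(2).* The preceding proof also applies with the exponential characteristic inverted. For schemes over the field, the six operations then preserve compact objects, and compact objects satisfy biduality [Ayo, §§2.2–2.3; BD, Theorem 2.4.9].

*Compact objects* are finite by C(1), since $\pi_Y$ is proper.

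*Direct images.* Formula (1.1) shows that $f_*$ preserves finite objects. Theorem 3.1 shows the same for extension by zero, and (6.1) then gives it for $f_!$.

*Inverse images.* Finiteness is Zariski local and is preserved by log smooth pullback. By (2.1), it remains to treat a strict closed immersion $i\colon Z\to X$, where $X$ has a chart. By Lemma 2.1 and (1.1), finiteness on $Z$ can be tested on the toric schemes $Z_Q$ for the induced chart. Proper base change for $\pi_{X_Q}$ identifies $\rho_{Z_Q}i^*F$ with the restriction of $\rho_{X_Q}F$, which is compact.

*Duality.* For vertical log smooth $g\colon Y\to X$, put $L_Y=\mathrm{Th}_g^{-1}\otimes D_{\underline Y}\mathbf 1$. This is a dualizing object on $\underline Y$. Theorem B(1) gives $g^*D_X\mathbf 1\simeq\pi_Y^!L_Y$. As $\pi_Y$ is proper, evaluation induces an isomorphism
$$\rho_YD_XF\simeq\underline{\mathrm{Hom}}(\rho_YF,L_Y).\tag{7.1}$$
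For finite $F$ the right side is compact. For arbitrary $Y$, the object $\rho_YD_XF$ is the direct image of $\rho_{Y^v}D_XF$, so it is compact too. Thus $D_XF$ is finite.

Applying (7.1) twice identifies $\rho_Y(F\to D_XD_XF)$, for vertical $Y$, with the biduality map of $\rho_YF$. That map is invertible, so $F\simeq D_XD_XF$.

*Remaining operations.* For finite $F$ we obtain $f^!F\simeq Df^*DF$, which is finite. For $A=g_\sharp\mathbf 1$ with $g$ vertical, the objects
$$A\otimes F\simeq g_!(\mathrm{Th}_g\otimes g^*F),\qquad\underline{\mathrm{Hom}}(A,F)\simeq g_*g^*F$$
are finite. The twists of these $A$ generate the compact objects as a thick subcategory. ∎

Theorem C does not assert that $f_*$ preserves compact objects, or that the tensor product of two finite objects is finite.
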